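\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\cores}{\operatorname{cor}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\sep}{\mathrm{sep}}

\begin{document}

\title{Metabelian groups as regular Galois groups over $\mathbb{Q}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

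\begin{abstract}
We show that every finite metabelian group is the Galois group of a $\qq$-regular extension of $\qq(t)$. The same holds for all extensions of metacyclic groups with abelian kernel, and for all supersolvable groups with metabelian Sylow subgroups. The proof works over any constant field, so these groups occur over every Hilbertian field.
\end{abstract}

\maketitle

\section{Introduction and main result}

Solvable groups are in an odd position in inverse Galois theory. By Shafarevich's theorem (see \cite[Chapter IX.6]{NSW}), all of them are Galois groups over $\qq$. The proof depends on class field theory, however, and does not show that they are \emph{regular} Galois groups over $\qq$, i.e., groups of Galois extensions $L/\qq(t)$ with $L\cap\overline{\qq}=\qq$. (See \cite{Debes} for a recent survey of the regular problem.) Even for $p$-groups, this is an open question.

The standard positive result is that the regular Galois groups over a field are closed under quotients and under \emph{split} extensions with abelian kernel. This yields the so-called semiabelian groups, among them the nilpotent groups of class $2$ and the solvable groups with abelian Sylow subgroups, see Thompson \cite{Thompson}, Dentzer \cite{Dentzer} and \cite[Chapter IV.2]{MM}. That method already fails for groups of derived length $2$, e.g., for certain groups of order $p^5$ and class $3$ (Lemma \ref{lem:notsemi}). As far as I know, the regular inverse Galois problem over $\qq$ has remained open for metabelian groups, and even for nilpotent groups of class $3$. We settle both cases.

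\begin{thm}
\label{thm:main}
Let $G$ be a finite group with abelian commutator subgroup, and let $k$ be a field. Then there is a $k$-regular Galois extension of $k(t)$ with group $G$. In particular, $G$ is a regular Galois group over $\qq$, and a Galois group over every Hilbertian field.
\end{thm}

Theorem \ref{thm:detail} and Corollary \ref{cor:classes} contain stronger statements, which also cover groups of derived length $3$. The case of interest is $k=\qq$, but other constant fields cause little extra work.

For the proof, we construct regular realizations $L/K$ of the abelianization $H$ of $G$ for which \emph{all} embedding problems with abelian kernel of a given exponent $m$ are solvable. If the $m$-th roots of unity are available, it suffices to have an element $z\in L^\times$ whose norm is a primitive $m$-th root of unity, and such that $z^m$ is a product of elements $h(y)/y$ with $h\in H$, $y\in L^\times$. By Hilbert's Theorem 90, this condition survives the addition of a cyclic layer, provided that finitely many given elements are norms from that layer. Such layers can always be found after adjoining new variables. To dispense with roots of unity, we replace the multiplicative group by suitable tori.

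Some related work should be mentioned. Over the larger constant field $\qq^{\ab}$, Basten's thesis \cite{Basten} asserts the regular realizability of all nilpotent groups; this does not yield realizations over $\qq$, and we do not use it. The embedding problems with abelian kernel which are solvable for \emph{every} $H$-extension were determined, in the presence of enough roots of unity, by Merkurjev and Scavia \cite{MS}. Our strategy of choosing each new layer with regard to an auxiliary radical extension of the previous one is a counterpart of the method of Scholz and Reichardt over number fields (see \cite[Chapter 2]{SerreT}), with a corestriction taking the place of Chebotarev's theorem.

\section{Prerequisites}

\subsection{Semiabelian groups}
A finite group $G$ is \emph{semiabelian} if there are groups $1=G_0,G_1,\dots,G_s=G$ such that each $G_i$ is a quotient of a semidirect product $A_i\rtimes G_{i-1}$ with $A_i$ finite abelian. The following known examples (cf.\ \cite{Dentzer}) are included only to show that Theorem \ref{thm:main} cannot be reduced to split embedding problems with abelian kernel.

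\begin{lemma}
\label{lem:notsemi}
Let $p\ge 5$ be a prime, and let $G$ be the free group on $d\ge 2$ generators in the variety of groups of exponent $p$ and class at most $3$. Then $G$ is metabelian, but not semiabelian.
\end{lemma}

\begin{proof}
Every group of class at most $3$ is metabelian. If $G$ were semiabelian, a chain as above with $s$ minimal would give an abelian normal subgroup $A$ with a proper supplement. Then $A$ contains an element $x$ outside the Frattini subgroup. This is part of a free generating system $x,y,\dots$ of $G$, and $[x,[x,y]]=1$. So the latter relation is a law of the variety. But it fails in the group of unitriangular $4\times4$ matrices over $\ff_p$.
\end{proof}

\subsection{Regular extensions}
For a field $K$, we denote by $K^{\sep}\subseteq\Kb$ a separable and an algebraic closure, and by $\Gamma_K=\Gal(K^{\sep}/K)=\Aut(\Kb/K)$ the absolute Galois group. Bold letters $\mathbf t,\uu$ stand for finite tuples of independent transcendentals.

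A field extension $L/k$ is \emph{regular} if $L$ and $\overline k$ are linearly disjoint over $k$. This property is transitive and passes to subextensions. A finite Galois extension $L/k(\mathbf t)$ is \emph{$k$-regular} if $L/k$ is regular, or equivalently if $[Lk^{\sep}:k^{\sep}(\mathbf t)]=[L:k(\mathbf t)]$. A \emph{regular Galois group over $k$} is the group of a $k$-regular Galois extension of $k(t)$. For the following facts, see Proposition 16.3.5, Proposition 16.2.8 and Section 2.6 of \cite{FJ}, respectively.

\begin{prop}
\label{prop:fj}
Let $k$ be any field.
\begin{itemize}
\item[a)] Every finite abelian group is a regular Galois group over $k$.
\item[b)] The group of a $k$-regular Galois extension of $k(\mathbf t)$ is a regular Galois group over $k$.
\item[c)] Regular extensions of $k$ which are algebraically independent over $k$ are linearly disjoint over $k$, and their compositum is regular over $k$.
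\end{itemize}
\end{prop}

\subsection{Embedding problems}
Let $L/K$ be a finite Galois extension with group $H$. An \emph{embedding problem} for $L/K$ is an exact sequence of finite groups
\begin{equation}
\label{eq:ep}
1\to A\to G\to H\to 1,
\end{equation}
and $A$ is its \emph{kernel}. A \emph{solution} is a continuous homomorphism $\psi:\Gamma_K\to G$, not necessarily onto, which lifts the restriction map $\Gamma_K\to H$. If $A$ is abelian, a solution exists if and only if the class of \eqref{eq:ep} lies in the kernel of the inflation map $H^2(H,A)\to H^2(\Gamma_K,A)$. This is Hoechsmann's criterion, see \cite[Prop.\ 3.5.9]{NSW}.

Part a) of the next lemma is essentially the classical argument behind the realization of semiabelian groups (cf.\ \cite{Saltman}, \cite[Chapter IV.2]{MM}). We give the proof since we need the additional information in b).

\begin{lemma}
\label{lem:twist}
Assume that $A$ is abelian and that \eqref{eq:ep} has a solution. Let $M/K$ be a finite Galois extension containing $L$.
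\begin{itemize}
\item[a)] For suitable $\uu$, there is a Galois extension $L'/K(\uu)$ with group $G$ such that $L'\supseteq L$, restriction to $L$ induces the given map $G\to H$, and $L'/L$ is regular.
\item[b)] If \eqref{eq:ep} splits, then $L'$ can be chosen with the following further property. For every field $E$ with $L\subseteq E\subseteq M$, the homomorphism $\Gamma_{E(\uu)}\to A$ given by restriction to $L'$ lies in the image of the corestriction
\[
\cores:\Hom(\Gamma_{M(\uu)},A)\to\Hom(\Gamma_{E(\uu)},A).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $a_1,\dots,a_n$ be a basis of $M/K$. Set $\uu=(u_1,\dots,u_n)$ and $v=\sum a_iu_i$, and identify $S=\Gal(M/K)$ with $\Gal(M(\uu)/K(\uu))$. The matrix $(\gamma a_i)_{\gamma\in S,\,i\le n}$ is invertible, so the conjugates $\gamma v$ are algebraically independent over $M$ and generate $M(\uu)$. The group $\Gamma_{K(\uu)}$ acts on $A$ through $H$, with $\Gamma_{L(\uu)}$ acting trivially. Let $\Gamma^0$ be the kernel of $\Gamma_{K(\uu)}\to\Gamma_K$.

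Choose an $M$-regular Galois extension $N/M(v)$ with group $A$, and let $\beta:\Gamma_{M(\uu)}\to A$ be given by restriction to $N$. For $\gamma\in S$, the conjugate homomorphism $\gamma_*\beta$ belongs in the same way to an $M$-regular $A$-extension $N_\gamma$ of $M(\gamma v)$. By Proposition \ref{prop:fj}c), the compositum of the $N_\gamma$ is $M$-regular of degree $|A|^n$ over $M(\uu)$. Therefore $(\gamma_*\beta)_{\gamma\in S}$ maps $\Gamma^0$ onto $A^n$.

Let $\xi:\Gamma_{K(\uu)}\to A$ be a cocycle representing the corestriction of $\beta$. For $L\subseteq E\subseteq M$, the double coset formula \cite[Prop.\ 1.5.6]{NSW} gives
\begin{equation}
\label{eq:mackey}
\xi|_{\Gamma_{E(\uu)}}=\cores_{M(\uu)/E(\uu)}\Bigl(\sum_\gamma\gamma_*\beta\Bigr),
\end{equation}
where $\gamma$ runs through representatives of $\Gal(M/E)\backslash S$. This is an equality of homomorphisms, as $\Gamma_{E(\uu)}$ acts trivially on $A$. The case $E=M$ shows that $\xi(\Gamma^0)=A$.

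Now let $\psi$ be a solution of \eqref{eq:ep}, inflated to $\Gamma_{K(\uu)}$. Then $\psi'(g)=\xi(g)\psi(g)$ defines a homomorphism $\Gamma_{K(\uu)}\to G$. It lifts the map onto $H$ and satisfies $\psi'(\Gamma^0)=A$, so it is onto. Let $L'$ be the fixed field of its kernel. Then $[L'K^{\sep}:K^{\sep}(\uu)]=|A|=[L':L(\uu)]$, which shows a). In the split case, take for $\psi$ the solution given by a section $H\to G$. Then $\psi'$ and $\xi$ agree on $\Gamma_{L(\uu)}$, and b) follows from \eqref{eq:mackey}.
\end{proof}

\subsection{Quasi-trivial tori}
The \emph{quasi-trivial torus} attached to a finite \'etale $k$-algebra $B$ is the algebraic group $T$ with $T(E)=(E\otimes_kB)^\times$ for all fields $E\supseteq k$. \emph{We write the group law of tori additively.}

We need a substitute for the Kummer sequence together with a rational primitive root of unity. Describing cyclic extensions by means of tori is standard (cf.\ \cite[Chapter 4]{SerreT}), and for odd prime powers the map $\theta$ below is the one underlying Saltman's generic cyclic extensions \cite{Saltman}. For powers of $2$, some care is needed to obtain the rational point $\omega$.

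\begin{lemma}
\label{lem:kummer}
Let $m\ge1$ be invertible in the field $k$. Then there exist quasi-trivial $k$-tori $Q$ and $P$, a homomorphism $\theta:Q\to P$ over $k$, and a point $\omega\in Q(k)$ with $\theta(\omega)=0$, such that the following hold for every field $K\supseteq k$.
\begin{itemize}
\item[i)] The map $\theta:Q(\Kb)\to P(\Kb)$ is onto.
\item[ii)] Its kernel $D$ admits a $\Gamma_K$-invariant homomorphism $\lambda:D\to\zz/m$ with $\lambda(\omega)=1$.
\end{itemize}
\end{lemma}

\begin{proof}
If $k$ contains a primitive $m$-th root of unity $\omega$, take $Q=P=\mathbb{G}_m$ and the $m$-th power map. This settles $m\le2$. By taking products and using the Chinese remainder theorem, we may thus assume that $m=\ell^a>2$ is a prime power.

Let $\Phi_m$ be the $m$-th cyclotomic polynomial, $B=k[X]/(\Phi_m)$, and $\zeta\in B$ the class of $X$. Let $T$ be the torus attached to $B$. The group $\Delta=(\zz/m)^\times$ acts on $B$ by $\sigma_b(\zeta)=\zeta^b$. The resulting action of $\zz[\Delta]$ on $T(\Kb)$ commutes with $\Gamma_K$. Evaluation at the roots of $\Phi_m$ identifies $T(\Kb)$ with the group of maps $x:\Delta\to\Kb^\times$, in such a way that $(\sigma_bx)(i)=x(bi)$.

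If $\ell$ is odd, let $r>1$ be a primitive root modulo $\ell^2$, and set $U=T(\Kb)$. If $\ell=2$, let $r=5$ and $\iota=\sigma_{-1}$, and let $U$ be the kernel of $1+\iota$ on $T(\Kb)$; note that here $\Delta=\{\pm1\}\times\langle5\rangle$. Let $f$ be the order of $r$ in $\Delta$. In both cases, $m$ is the exact power of $\ell$ dividing $r^f-1$, and restriction identifies $U$ with the group of all maps $\langle r\rangle\to\Kb^\times$. In particular, $U$ is divisible. As $\sigma_r-r$ divides $\sigma_r^f-r^f=1-r^f$ in $\zz[\Delta]$, it maps $U$ onto $U$. Its kernel $D_0\subseteq U$ embeds into the group of $(r^f-1)$-th roots of unity via $x\mapsto x(1)$, and contains the element $\zeta\in T(k)$ of order $m$. So $\langle\zeta\rangle$ is the Sylow $\ell$-subgroup of $D_0$. Projection onto it gives a $\Gamma_K$-invariant homomorphism $\lambda_0:D_0\to\zz/m$ with $\lambda_0(\zeta)=1$.

For odd $\ell$, we can now take $Q=P=T$, $\theta=\sigma_r-r$, $\omega=\zeta$ and $\lambda=\lambda_0$.

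For $\ell=2$, let $T^+\subseteq T$ be the torus attached to the fixed algebra of $\iota$ in $B$. The description by maps on $\Delta$ shows that
\[
0\to T^+(\Kb)\to T(\Kb)\xrightarrow{\,1-\iota\,}U\to0
\]
is exact. Put $\alpha=\sigma_5-3+2\iota$, so that $(1-\iota)\alpha=(\sigma_5-5)(1-\iota)$. Define
\[
Q=T\times T^+,\qquad P=T,\qquad\theta(x,y)=\alpha x-y.
\]
Then $(1-\iota)\theta(x,y)=(\sigma_5-5)(1-\iota)x$. Hence $(1-\iota)\theta$ maps $Q(\Kb)$ onto $U$. Since the image of $\theta$ also contains $T^+(\Kb)$, we get i). The same formula shows that $(1-\iota)x\in D_0$ for $(x,y)\in D$, and we set $\lambda(x,y)=\lambda_0((1-\iota)x)$. Finally, let $x_0$ be the element $1+\zeta$ of the ring $B$. It is a unit because $\Phi_m(-1)=2$, and $(1-\iota)x_0$ is the quotient $(1+\zeta)/(1+\zeta^{-1})=\zeta$. Thus $(1-\iota)\alpha x_0=(\sigma_5-5)\zeta=0$, i.e., $\alpha x_0\in T^+(k)$. The point $\omega=(x_0,\alpha x_0)$ satisfies $\theta(\omega)=0$ and $\lambda(\omega)=1$.
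\end{proof}

\section{Regular Galois realizations with group $A.H$}

In Sections \ref{sec:cond} and \ref{sec:layers}, we fix a field $k$, an integer $m\ge1$ invertible in $k$, and data $Q,P,\theta,\omega$ as in Lemma \ref{lem:kummer}. All fields are assumed to contain $k$. For a finite group $H$, we write $N_H=\sum_{h\in H}h\in\zz[H]$.

\subsection{A norm condition}
\label{sec:cond}
We first give one condition which removes the obstructions to all embedding problems with abelian kernel of exponent dividing $m$.

\begin{defi}
\label{def:N}
A finite Galois extension $L/K$ with group $H$ \emph{satisfies $(N_m)$} if there are points $z\in Q(L)$ and $y_h\in P(L)$ ($h\in H$), and an integer $e$ coprime to $m$, such that
\begin{equation}
\label{eq:N}
N_Hz=e\,\omega\qquad\text{and}\qquad\theta(z)=\sum_{h\in H}(h-1)y_h.
\end{equation}
\end{defi}

For $P=\mathbb{G}_m$, the second equation says that $\theta(z)$ is $R$-equivalent to the identity on the norm one torus of $L/K$, by a result of Colliot-Th\'el\`ene and Sansuc \cite{CTS}. We do not need this interpretation, but the next proof uses a free presentation of the augmentation ideal, as theirs does.

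\begin{prop}
\label{prop:crit}
Assume that $L/K$ satisfies $(N_m)$, and let $H=\Gal(L/K)$. Then the inflation map $H^2(H,A)\to H^2(\Gamma_K,A)$ is zero for every $H$-module $A$ with $mA=0$.
\end{prop}

\begin{proof}
Let $\Lambda=\zz[H]$, with augmentation map $\epsilon$ and augmentation ideal $I$. Let $F$ be the free left $\Lambda$-module with basis $(b_h)_{h\in H}$, and define $\partial:F\to I$ by $\partial b_h=h^{-1}-1$. We obtain exact sequences of $\Lambda$-modules
\begin{equation}
\label{eq:res}
0\to I\to\Lambda\xrightarrow{\epsilon}\zz\to0,\qquad 0\to R\to F\xrightarrow{\partial}I\to0.
\end{equation}
All terms are free over $\zz$, so the sequences remain exact modulo $m$. Denote their connecting homomorphisms by $\delta_1$ and $\delta_2$, and set $\kappa=\delta_2\delta_1(1)\in H^2(H,R)$. Up to sign, the map $\mu\mapsto\mu_*\kappa$ is the composite of the connecting maps
\[
\Hom_\Lambda(R,A)\to\Ext^1_\Lambda(I,A)\to\Ext^2_\Lambda(\zz,A)=H^2(H,A).
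\]
Both are onto, since $F$ and $\Lambda$ are free. Every $\mu:R\to A$ factors through $R/mR$. It therefore suffices to show that the image $\overline\kappa$ of $\kappa$ in $H^2(\Gamma_K,R/mR)$ is zero.

In what follows, tensor products are taken over $\zz$ and carry the diagonal action of $\Gamma_K$. The maps $\partial,\epsilon$ are applied to the first factor, and $\theta,\lambda$ to the second. With $z,y_h,e$ as in \eqref{eq:N}, set
\[
Z=\sum_{\sigma\in H}\sigma\otimes\sigma z\in\Lambda\otimes Q(\Kb),\qquad
Y=\sum_{h\in H}\sum_{\sigma\in H}\sigma b_h\otimes\sigma y_h\in F\otimes P(\Kb).
\]
Both elements are fixed by $\Gamma_K$. We have $\epsilon Z=e\omega$, and in $\Lambda\otimes P(\Kb)$,
\[
\partial Y=\sum_{h,\sigma}(\sigma h^{-1}-\sigma)\otimes\sigma y_h
=\sum_\sigma\sigma\otimes\sigma\Bigl(\sum_h(h-1)y_h\Bigr)=\theta Z.
\]
By Lemma \ref{lem:kummer}, the sequence $0\to D\to Q(\Kb)\to P(\Kb)\to0$ is exact, and it remains so after tensoring with $F$ or $\Lambda$. Choose $\tilde Y\in F\otimes Q(\Kb)$ with $\theta\tilde Y=Y$. Then $c(g)=\tilde Y-g\tilde Y$ is a continuous cocycle of $\Gamma_K$ with values in $F\otimes D$. Moreover, $W=Z-\partial\tilde Y$ is killed by $\theta$, so it lies in $\Lambda\otimes D$. It satisfies
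\[
\epsilon W=e\omega,\qquad gW-W=\partial c(g)\quad(g\in\Gamma_K).
\]
Applying the invariant homomorphism $\lambda:D\to\zz/m$, we get an element $w\in\Lambda/m\Lambda$ and a cocycle $\overline c:\Gamma_K\to F/mF$ with $\epsilon w=e$ and $gw-w=\partial\overline c(g)$. This says that $\delta_1(e)\in H^1(\Gamma_K,I/mI)$ comes from $H^1(\Gamma_K,F/mF)$. Hence $e\overline\kappa=\delta_2\delta_1(e)=0$. As $e$ is coprime to $m$, it follows that $\overline\kappa=0$.
\end{proof}

\subsection{Cyclic layers with prescribed norms}
\label{sec:layers}
Our next aim is to enlarge the Galois group while keeping $(N_m)$. This requires cyclic extensions from which given elements are norms. Over number fields, abelian extensions with prescribed norms were obtained by Frei, Loughran and Newton \cite{FLN}. Since we are free to adjoin variables, a short argument works over any field.

\begin{lemma}
\label{lem:norms}
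Let $L/K$ be a finite Galois extension with group $H$, and let $H$ act on a cyclic group $C$ of order $n$. Set $q=1$ in characteristic $0$, and let $q$ be the $p$-part of $n$ in characteristic $p>0$. Let $T_1,\dots,T_s$ be quasi-trivial $k$-tori, and let $x_j\in T_j(L)$. Then for suitable $\uu$, there is a Galois extension $L'/K(\uu)$ with group $C\rtimes H$ such that
\begin{itemize}
\item[i)] $L'$ is a regular extension of $L$, and restriction to $L$ is the projection $C\rtimes H\to H$;
\item[ii)] $qx_j\in N_C\,T_j(L')$ for all $j$.
\end{itemize}
\end{lemma}

\begin{proof}
Replacing the $T_j$ by their product, we may assume that there is only one torus $T$, attached to an algebra $B$, and one point $x$. Write $L\otimes_kB=\prod_iE_i$ with finite extensions $E_i$ of $L$ inside $K^{\sep}$, and let $a_i\in E_i^\times$ be the components of $x$. As $n/q$ is invertible in $K$, there is a finite Galois extension $M/K$ containing $L$, all $E_i$, and an $(n/q)$-th root of each $a_i$. Then $a_i^q$ is an $n$-th power in $M$.

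Apply Lemma \ref{lem:twist}b) to the group $C\rtimes H$ and the field $M$. The resulting field $L'$ satisfies i). By regularity of $L'/L$, we have
\begin{equation}
\label{eq:factors}
T(L')=\prod_i(L'\otimes_LE_i)^\times=\prod_i(L'E_i)^\times,
\end{equation}
where each $L'E_i/E_i(\uu)$ is a cyclic field extension with group $C$. We have to show that $a_i^q$ is a norm in this extension.

Fix an embedding $C\to\qq/\zz$, and let $\chi_i$ be the corresponding character of $\Gamma_{E_i(\uu)}$. An element $a\in E_i(\uu)^\times$ is a norm from $L'E_i$ if and only if the class $(\chi_i,a)\in\Br(E_i(\uu))$ vanishes, see \cite[Chapter XIV, \S1]{SerreL}. This class is the cup product of $a$ with $\chi_i$, viewed as an element of $H^2(\Gamma_{E_i(\uu)},\zz)$. By construction, $\chi_i=\cores(\chi_i')$ for a character $\chi_i'$ of $\Gamma_{M(\uu)}$ with $n\chi_i'=0$. The projection formula \cite[Prop.\ 1.5.3]{NSW} yields
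\[
(\chi_i,a_i^q)=\cores_{M(\uu)/E_i(\uu)}(\chi_i',a_i^q)=0,
\]
because $a_i^q$ is an $n$-th power in $M$.
\end{proof}

\begin{prop}
\label{prop:step}
Let $L/K$ be a finite Galois extension with group $H$ satisfying $(N_m)$, and let $H$ act on a finite cyclic group $C$. Then for suitable $\uu$, there is a Galois extension $L'/K(\uu)$ with group $C\rtimes H$ which satisfies $(N_m)$, and such that $L'$ is a regular extension of $L$.
\end{prop}

\begin{proof}
Let $z,y_h,e$ be as in \eqref{eq:N}. Apply Lemma \ref{lem:norms} to the points $z$ and $y_h$ ($h\in H$). This gives a field $L'$ and points $z'\in Q(L')$, $y_h'\in P(L')$ with
\[
N_Cz'=qz,\qquad N_Cy_h'=qy_h.
\]
We regard $H$ as a subgroup of $H'=C\rtimes H$. Then
\[
N_{H'}z'=N_HN_Cz'=qe\,\omega,
\]
and $qe$ is coprime to $m$, since $m$ is invertible in $k$. Next, consider
\[
w=\theta(z')-\sum_{h\in H}(h-1)y_h'\in P(L').
\]
As $C$ is normal in $H'$, the element $N_C$ is central in $\zz[H']$. Therefore
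\[
N_Cw=q\Bigl(\theta(z)-\sum_{h\in H}(h-1)y_h\Bigr)=0.
\]
As in \eqref{eq:factors}, the $C$-module $P(L')$ is a product of multiplicative groups of cyclic field extensions with group $C$. So if $\tau$ generates $C$, Hilbert's Theorem 90 provides $y\in P(L')$ with $w=(\tau-1)y$. Thus
\[
\theta(z')=(\tau-1)y+\sum_{h\in H}(h-1)y_h',
\]
and $L'/K(\uu)$ satisfies $(N_m)$.
\end{proof}

\subsection{The main result}
We can now prove a more general form of Theorem \ref{thm:main}. Here $m$ need not be invertible in $k$.

\begin{thm}
\label{thm:detail}
Let $k$ be a field and $m\ge1$ an integer. Let $H_0$ be a regular Galois group over $k$ of order coprime to $m$ (e.g., $H_0=1$). For $i=1,\dots,s$, let $H_i=C_i\rtimes H_{i-1}$ be a semidirect product with $C_i$ finite cyclic, and let $H$ be a quotient of $H_s$. Then
\begin{itemize}
\item[a)] for suitable $\mathbf t$, there is a $k$-regular Galois extension $L/k(\mathbf t)$ with group $H$ for which every embedding problem with abelian kernel of exponent dividing $m$ has a solution;
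\item[b)] every finite group $G$ having an abelian normal subgroup $A$ of exponent dividing $m$ with $G/A\cong H$ is a regular Galois group over $k$.
\end{itemize}
\end{thm}

\begin{proof}
Let $m'$ be the largest divisor of $m$ which is invertible in $k$, and fix data $Q,P,\theta,\omega$ as in Lemma \ref{lem:kummer} for $m'$. Let $L_0/k(t)$ be a $k$-regular Galois extension with group $H_0$. It satisfies $(N_{m'})$, with $z=\omega$, $e=|H_0|$ and all $y_h=0$. Applying Proposition \ref{prop:step} $s$ times, we obtain a rational function field $K=k(\mathbf t)$ and a Galois extension $L_s/K$ with group $H_s$ satisfying $(N_{m'})$. It is $k$-regular by transitivity of regularity. Let $L\subseteq L_s$ be the subfield with $\Gal(L/K)=H$.

Let $A$ be a finite $H$-module with $mA=0$. We claim that the inflation map $H^2(H,A)\to H^2(\Gamma_K,A)$ is zero. We may assume that $A$ is an $\ell$-group for a prime $\ell$. If $\ell$ is the characteristic of $K$, then $H^2(\Gamma_K,A)=0$, since $\Gamma_K$ has cohomological $\ell$-dimension at most $1$ (\cite[Chapter II.2.2]{SerreG}). Otherwise $m'A=0$. As the inflation map factors through $H^2(H_s,A)$, the claim follows from Proposition \ref{prop:crit}. Hoechsmann's criterion now gives a).

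For $G$ as in b), the embedding problem $1\to A\to G\to H\to1$ for $L/K$ has a solution by a). Lemma \ref{lem:twist}a), with $M=L$, yields a Galois extension $L'/k(\mathbf t,\uu)$ with group $G$ such that $L'$ is regular over $L$, and hence over $k$. We conclude by Proposition \ref{prop:fj}b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $A$ be the commutator subgroup of $G$, and write $G/A=C_1\times\dots\times C_s$ with cyclic factors. Apply Theorem \ref{thm:detail}b) with $m=|A|$, $H_0=1$ and $H_i=C_i\times H_{i-1}$. If $k$ is Hilbertian, specializing $t$ gives a Galois extension of $k$ with group $G$.
\end{proof}

\begin{cor}
\label{cor:classes}
The following finite groups $G$ are regular Galois groups over every field.
\begin{itemize}
\item[a)] Nilpotent groups of class at most $3$, and groups of order dividing $p^5$ for a prime $p$.
\item[b)] Groups with an abelian normal subgroup $A$ such that $G/A$ is a direct product of metacyclic groups.
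\item[c)] Supersolvable groups all of whose Sylow subgroups are metabelian.
\end{itemize}
\end{cor}

\begin{proof}
The groups in a) are well known to be metabelian. A metacyclic group is a quotient of a semidirect product of two finite cyclic groups. So in b), the group $H=G/A$ is of the form required in Theorem \ref{thm:detail}, with $H_0=1$.

For c), we use induction on $|G|$. Let $\ell$ be the largest prime divisor of $|G|$. As $G$ is supersolvable, it has a normal Sylow $\ell$-subgroup $S$, and $G=S\rtimes H_0$ by the Schur--Zassenhaus theorem. By induction, $H_0$ is a regular Galois group. The commutator subgroup $A$ of $S$ is abelian and normal in $G$. Set $V=S/A$.

The $\ff_\ell[H_0]$-module $V/\ell V$ is semisimple. Its composition factors are chief factors of $G$, so they are one-dimensional. Since the kernel of $\Aut(V)\to\Aut(V/\ell V)$ is an $\ell$-group, $H_0$ acts on $V$ through an abelian group of exponent dividing $\ell-1$. The characters of this group take values in $\zz_\ell^\times$, so $V$ is the direct sum of the corresponding eigenspaces. Every subgroup of an eigenspace is $H_0$-stable. Hence $V=C_1\oplus\dots\oplus C_s$ with $H_0$-stable cyclic subgroups $C_i$. Now apply Theorem \ref{thm:detail}b) with $m=|S|$ and $H_i=(C_1\oplus\dots\oplus C_i)\rtimes H_0$, noting that $H_s=G/A$.
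\end{proof}

\begin{remark}
The proof of Proposition \ref{prop:step} needs the new cyclic layer to be split. For a non-split layer of order dividing $m$, Proposition \ref{prop:crit} still provides solutions. I do not know whether one can arrange for $z$ and the $y_h$ to be norms from one of them. The case of arbitrary nilpotent groups over $\qq$ is therefore left open.
\end{remark}

\end{document}
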